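\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}

\title{Boundary values of quasiregular maps on the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In each dimension $n\geq3$ there is a constant $K$ such that every
measurable map of the unit sphere into a domain $\Omega\subset\R^n$ is,
almost everywhere, the boundary function of a non-constant
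$K$-quasiregular map of the unit ball into $\Omega$. If the dilatation
may depend on $\epsilon>0$, then every Lipschitz map of the sphere is
the boundary function of a bounded quasiregular map off a set of
Hausdorff dimension at most $\epsilon$. There is also a bounded
quasiregular map whose radial limits exist only on a set of packing
dimension at most $\epsilon$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $n\geq 3$, let $\B$ be the unit ball of $\R^n$, and let
$\St=\partial\B$. A continuous map $f\in W^{1,n}_{loc}(\B,\R^n)$ is
{\sf $K$-quasiregular} if
\[
\|Df\|^n\leq K\det Df\qquad\mbox{a.e.}
\]
Write $f^*(\zeta)$ for the nontangential limit of $f$ at
$\zeta\in\St$, when it exists. For bounded $f$ this is the same as the
radial limit \cite{MR}.

\begin{theorem}\label{thm:main}
There is a constant $K=K(n)$ such that for every domain
$\Omega\subset\R^n$, every finite Borel measure $\mu$ on $\St$, and
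every Borel map $g:\St\to\Omega$, there is a non-constant
$K$-quasiregular map $f:\B\to\Omega$ with $f^*=g$ $\mu$-almost
everywhere.
\end{theorem}

At the cost of a larger dilatation, the same construction controls $f$
along all radii outside a set of arbitrarily small dimension.

\begin{theorem}\label{thm:small}
For every $\epsilon>0$ there are a quasiregular map $f:\B\to\B$, a point
$e\in\St$, and a set $E\subset\St$ of Hausdorff dimension at most
$\epsilon$, such that $f^*=e$ on $\St\setminus E$. Moreover,
$\operatorname{ess\,inf}\|Df\|>0$.
\end{theorem}

\begin{theorem}\label{thm:fatou}
For every $\epsilon>0$ there is a bounded quasiregular map of $\B$ whose
radial limits exist only on a set of packing dimension, and hence of
Hausdorff dimension, at most $\epsilon$. This set can be made disjoint
from any given $X\subset\St$ of Hausdorff dimension less than $n-1$.
\end{theorem}

Our starting point is the theorem of Poggi-Corradini \cite{PC}: if an
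analytic function on the disk covers, counting multiplicity, less than
the full area of a disk about $f(0)$, then it maps a universal
neighborhood of $0$ into that disk. Marshall \cite{M} had conjectured
this as a step toward the Chang--Marshall inequality for boundary values
\cite{CM}, whose best constant was recently found in \cite{FI}. The
quasiregular version asked for in \cite{PC} was proved by
Poggi-Corradini and Rajala \cite{PCR}. They deduced that a bound on the
volume of $f(\B)$, counting multiplicity, gives uniform exponential
integrability of $f^*-f(0)$.

For analytic functions one can forget the multiplicity. The set $f(\B)$
alone governs the boundary values, by the theorems of Fatou, of F.~and
M.~Riesz, and of Ess\'en \cite{E}. The question of what remains of this
in space goes back to Martio and Rickman \cite{MR}. Limits exist almost
everywhere when the multiplicity grows slowly \cite{MR,KMV}, and locally
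injective maps have some radial limits \cite{Ra}. In the other
direction, Martio and Srebro \cite{MS} and Heinonen and Rickman
\cite[\S9.2]{HR} constructed bounded maps with no radial limits on
certain sets of dimension close to $n-1$. Pankka and Wu \cite{PW} did so
for the limit sets of a large class of Kleinian groups. All these sets
have dimension less than $n-1$, so they are covered by Theorem
\ref{thm:fatou}.

In the plane, small sets of radial limits are obtained by composing an
analytic function with a quasiconformal map that is very singular on the
circle \cite{BA,T}. That method is not available for $n\geq3$, because
quasiconformal self-maps of $\B$ preserve the null sets of $\St$.

We record two consequences before turning to the proofs.

\begin{corollary}\label{cor:lip}
For every $\epsilon>0$ there are $K=K(n,\epsilon)$ and a set
$E\subset\St$ of Hausdorff dimension at most $\epsilon$, such that every
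Lipschitz map $g:\St\to\R^n$ agrees on $\St\setminus E$ with the
boundary function of a non-constant bounded $K$-quasiregular map.
\end{corollary}

\begin{corollary}\label{cor:essen}
For every increasing unbounded $\Phi:[0,\infty)\to[0,\infty)$ there is a
$K(n)$-quasiregular map $f$ with $f(0)=0$, such that the set $f(\B)$ has
volume less than $1$, $f^*$ is finite a.e., and
$\int_\St\Phi(|f^*|)=\infty$.
\end{corollary}

Thus no integrability at all survives in the theorem of \cite{PCR} when
multiplicity is ignored.

\begin{proof}[Proof of Corollary \ref{cor:lip}:]
Extend $g$ to a Lipschitz map of $\overline\B$, and take $f,e,E$ from
Theorem \ref{thm:small}. The least singular value of $Df$ is bounded
below. So for large $M$ the least singular value of $M\,Df$ exceeds
$2\|Dg\|$ a.e., and $g+M(f-e)$ is as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:essen}:]
Apply Theorem \ref{thm:main} to an unbounded $\Omega$ of volume less
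than $1$ and a map $g$ with $\int_\St\Phi(|g|/2)=\infty$. Then subtract
the value at the origin.
\end{proof}

\begin{remark}
The maps are built in layers, and the interfaces between layers are sent
to immersed surfaces. In one layer the surface is curled at a fine
scale, inflated until it covers a prescribed sphere many times, and then
returned to the center of that sphere, except over small holes. The
dilatation does not depend on the amount of inflation, and does not
accumulate from layer to layer.

Several ingredients are classical. Replacing a wrongly oriented simplex
by its complement is Alexander's device \cite{Al}, and the inflation is
a map of Zorich type \cite{Zo}. Rapid oscillations in a slowly varying
frame come from Nash \cite{N}. The iterations are modeled on
Aleksandrov's construction of inner functions \cite{A} and on Wolff's
gap series for the $p$-Laplacian \cite{W}. Constructions with dilatation
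independent of the degree are central in \cite{R85,DP,PW}, but we do not
use the results of those papers.
\end{remark}

\begin{question}
Given an arbitrary set of measure zero in $\St$, is there a bounded
quasiregular map with no radial limit at any of its points?
\end{question}

\section{Two periodic models}\label{sec:models}
Put $d=n-1$, write points of $\R^n$ as $(x,t)$, and identify $\R^d$ with
$\R^d\times\{0\}$. {\sf Periodic} means $\Z^d$-periodic in $x$. A {\sf
sweep} from $\alpha$ to $\beta$ is a Lipschitz map
$G:\R^d\times[a,b]\to\R^n$ with
\[
G(\cdot,a)=\alpha,\qquad G(\cdot,b)=\beta,\qquad
\operatorname{ess\,inf}\det DG>0.
\]
Sweeps are quasiregular, and they can be concatenated. We will often use
the following fact about matrices: if $\det M>0$ and
$\|M^{-1}\|\|M'-M\|\leq1/2$, then
\begin{equation}\label{eq:pert}
\det M'>0,\qquad \|M'\|\leq2\|M\|,\qquad \|(M')^{-1}\|\leq2\|M^{-1}\|.
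\end{equation}

The first model is a spatial version of $z+e^{-iz}$.

\begin{lemma}\label{lem:G}
There are a periodic Lipschitz map $Z:\R^d\to\St$ with
$\operatorname{ess\,inf}\det(DZ,Z)>0$, constants $\Lambda,C_0\geq1$, and
a locally Lipschitz map $G:\R^d\times[0,\infty)\to\R^n$ such that
\[
G(x,0)=x,\qquad G(x,t)=x+\Lambda e^{t-1}Z(x)\quad\mbox{for $t\geq1$},
\]
and, almost everywhere,
\[
\det DG>0,\qquad |G-x|+\|DG\|\leq C_0e^t,\qquad
\|(DG)^{-1}\|\leq C_0e^{-t}.
\]
\end{lemma}

\begin{proof}
\emph{A planar sweep.} For $s\in\R$ and $t\geq-2$ let
\[
w(s,t)=s+i\max(0,3-|t-1|)+\min(1,t+2)\,e^{-2\pi i(s+it)}.
\]
For $t\leq-1$ the differential is close to the identity, and for
$t\geq1$ the exponential term dominates it. For $|t|\leq1$, $w$ is
analytic in $s+it$, with one simple critical point per period, in the
interior of the strip. Near such a point $w=w_0+\xi^2$ in a conformal
coordinate $\xi$. On a small disk $|\xi|\leq r$ we replace this by
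$w_0+r\xi^2/|\xi|$, in the same way in each period. For every
$R\geq e^{8\pi}$, restricting to $e^{2\pi t}\leq R$ now gives a planar
sweep $w=w_1+iw_2$ from $s$ to $s+Re^{-2\pi is}$. Here $w-s$ is periodic
and $|w_2|\leq R+3$.

\emph{From the plane to a torus.} Let $e_1,\dots,e_n$ be the standard
basis. We define smooth periodic immersions $\Upsilon_j(x_1,\dots,x_j)$
into the span of $e_1,\dots,e_j,e_n$. The unit normal $\nu_j$ in that
span is chosen so that
\[
\det(\partial_1\Upsilon_j,\dots,\partial_j\Upsilon_j,
e_{j+1},\dots,e_d,\nu_j)>0.
\]
Start with $\Upsilon_0=0$ and $\nu_0=e_n$. For a small $c_j>0$, the map
\[
\Upsilon_{j+1}=\Upsilon_j+c_j\big(\cos(2\pi x_{j+1})\,e_{j+1}
-\sin(2\pi x_{j+1})\,\nu_j\big)
\]
is again an immersion. For large $M$, take $w=w(x_{j+1},t)$ as above
with $R=c_jM$, and consider
\[
x+M\Upsilon_j+(w_1-x_{j+1})e_{j+1}+w_2\nu_j .
\]
Its Jacobian is
$\det Dw\cdot\det(v_1,\dots,v_j,e_{j+1},\dots,e_d,\nu_j)$, where
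$v_i=e_i+M\partial_i\Upsilon_j+w_2\partial_i\nu_j$. If $c_j$ is small
and $M$ is large, then $v_i/M$ is close to $\partial_i\Upsilon_j$. So
this is a sweep from $x+M\Upsilon_j$ to $x+M\Upsilon_{j+1}$. Put
$\Upsilon=\Upsilon_d$ and $\nu=\nu_d$. For all large $M$ we have
obtained a sweep from $x$ to $x+M\Upsilon$ that differs from $x$ by a
periodic map.

\emph{From the torus to the sphere.} Fix $\epsilon_0>0$ so small that
$\Upsilon+t\epsilon_0\nu$ has positive Jacobian for $0\leq t\leq2$. By
interpolation on a fine periodic triangulation with simplices of fixed
shapes, choose a piecewise affine $\alpha$ for which
$\alpha-\Upsilon-\epsilon_0\nu$ and its differential are uniformly very
small. Then
\begin{equation}\label{eq:collar}
\Upsilon+t(\alpha-\Upsilon)\quad(0\leq t\leq1),\qquad
\alpha+(t-1)\epsilon_0\nu\quad(1\leq t\leq2)
\end{equation}
are sweeps, with differentials as close as we like to that of
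$\Upsilon+t\epsilon_0\nu$. After a small translation of $\alpha$, the
hyperplane containing $\alpha(\sigma)$ misses $0$ for every $d$-simplex
$\sigma$.

We continue from $\alpha$ by the map $t\alpha(x)$, $t\geq1$. Its
Jacobian is $t^d\det(D\alpha,\alpha)$, and $\det(D\alpha,\alpha)$ is a
non-zero constant on each $\sigma$. Suppose that this constant is
negative. Let $Q_0$ be the convex cone spanned by $\alpha(\sigma)$, and
let $Q$ be the image of $\sigma\times[1,\infty)$, which is $Q_0$ with
its tip cut off. Choose a unit vector $v$ interior to $Q_0$, and write
points as $p+sv$ with $p\perp v$. Then
\[
Q_0=\{s\geq h_0(p)\},\qquad Q=\{s\geq h(p)\},
\]
where $h_0$ and $h$ are piecewise affine, $h_0$ is positively
homogeneous, and $h-h_0$ has compact support. Take a smooth compactly
supported $\chi$ with $\chi(h(p))=1$ on that support and
$|\chi'|\max|h-h_0|\leq1/4$. Define
\[
\mathcal R(p+sv)=p+\big(2h_0(p)+2\chi(s)(h-h_0)(p)-s\big)v.
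\]
This map is Lipschitz, fixes $\partial Q$ pointwise, and has Jacobian at
most $-1/2$. Off a compact set it is piecewise linear and positively
homogeneous. On $\sigma\times[1,\infty)$ we replace $t\alpha$ by
$\mathcal R(t\alpha)$. This does not change the values on the boundary
of that prism.

After all such replacements the Jacobian is bounded below by a positive
constant. For large $t$ the map equals $t\beta(x)$, where $\beta$ is
periodic and piecewise affine, and $\det(D\beta,\beta)$ is a positive
constant on each piece. In particular $\beta\neq0$. Put
$Z=\beta/|\beta|$, so that
$\det(DZ,Z)=|\beta|^{-n}\det(D\beta,\beta)$. If $0<r_0<r_1$ are periodic
Lipschitz functions, then
\begin{equation}\label{eq:radial}
\big((1-t)r_0+tr_1\big)Z,\qquad 0\leq t\leq1,
\end{equation}
is a sweep. Altogether we have a periodic sweep $G_0$ from $\Upsilon$ to
$R_0Z$, for some constant $R_0>0$.

For large $M$, $x+MG_0$ is a sweep by (\ref{eq:pert}). Hence there is a
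sweep from $x$ to $x+\Lambda Z$, where $\Lambda=MR_0$. Parametrize it by
$0\leq t\leq1$, and extend it to $t\geq1$ by the formula in the
statement. If $M$ is large, the estimates for $t\geq1$ follow from
(\ref{eq:pert}) by comparing $DG$ with $\Lambda e^{t-1}(DZ,Z)$.
\end{proof}

We fix $Z$, $G$, $\Lambda$ and $C_0$, which depend only on $n$. The
second model removes the branching from the surface and brings most of
it back to the origin.

\begin{lemma}\label{lem:W}
For each $0<\theta\leq1/4$ there is a periodic sweep $W$ from $Z$ to a
smooth immersion $Y$, such that $|W|\leq1+\theta$, and
$|Y(x)|\leq\theta$ whenever $\dist(x,\Z^d)\geq1/4$.
\end{lemma}

\begin{proof}
We work over the torus $\T=\R^d/\Z^d$ and keep the notation of the last
proof. By (\ref{eq:radial}) there is a sweep from $Z$ to $M\beta$ for
large $M$. We first continue it by a map $W_0$ on $\T\times[0,2]$ that
has poles.

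For $1\leq t\leq2$ let $W_0=c(\alpha+(t-1)\epsilon_0\nu)$, with $c>0$ so
small that $|W_0|\leq\theta/2$ there. Triangulate $\T\times[0,1]$ so
that $\beta$ is affine on the simplices in $t=0$ and $\alpha$ on those
in $t=1$. After subdividing, each simplex meets the boundary in a single
face or not at all. Map the boundary by $M\beta$ and $c\alpha$, send the
interior vertices to points in general position, and extend affinely.
Then no $n$-simplex degenerates.

If an $n$-simplex is mapped with negative Jacobian, let $\Delta$ be its
image, $b$ the barycenter of $\Delta$, and $m$ the Minkowski functional
of $\Delta-b$. On this simplex compose with the inversion
$b+z\mapsto b+z/m(z)^2$. The inversion fixes $\partial\Delta$, and its
differential is
\begin{equation}\label{eq:inv}
m(z)^{-2}\Big(I-\frac{2\,z\otimes\xi}{m(z)}\Big),\qquad \xi=\nabla m(z).
\end{equation}
Since $\langle\xi,z\rangle=m(z)$, the determinant is $-m(z)^{-2n}$. The
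resulting map $W_0$ has finitely many poles. Outside any neighborhood of
them it is Lipschitz, with Jacobian bounded below by a positive
constant.

Call a point {\sf regular} if, in some neighborhood of it, the map is
Lipschitz and its differential lies a.e.\ in a compact convex set of
matrices with positive determinant. Let $\Sigma$ be the $(n-2)$-skeleton
of the triangulation. We claim that all points of
$(\T\times(0,2))\setminus\Sigma$ other than the poles are regular. For
$t>1$ this follows from the choice of $\alpha$ in (\ref{eq:collar}).
Inside an inverted simplex, it holds because (\ref{eq:inv}) has the same
determinant for every $\xi$ in the subdifferential of $m$ at $z$. At an
interior point of an $(n-1)$-face there are two one-sided differentials.
They agree on a hyperplane, so the determinant is affine, and therefore
positive, on the segment between them. This proves the claim.

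Removing $\Sigma$ does not disconnect $\T\times(0,5/4)$, and $n\geq3$.
So we can join the poles to the level $t=7/4$ by disjoint smooth simple
arcs that miss $\Sigma$, and whose parts in $t\geq5/4$ are vertical
segments over $|x|<1/8$. Let $\Theta$ be a diffeomorphism, supported in
thin neighborhoods of these arcs, that slides each pole to the other end
of its arc. Then $W_1=W_0\circ\Theta^{-1}$ has no poles in $t\leq3/2$.
Every point of the level $t=3/2$ is regular for $W_1$, and on that level
$|W_1|\leq\theta/2$ outside $|x|<1/4$.

Replace $W_1$ by $W_1+\chi(t)(\widetilde W_1-W_1)$. Here $\chi$ is a
cutoff equal to $1$ near $3/2$ and supported in levels consisting of
regular points, and $\widetilde W_1$ is a very fine mollification of
$W_1$. Up to an arbitrarily small error, the new differential is an
average of nearby values of $DW_1$. By compactness its determinant is
still bounded below. So the restriction to $t\leq3/2$ is a sweep that
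ends in a smooth immersion, of modulus at most $\theta$ outside
$|x|<1/4$.

Finally, compose the whole sweep with a radial diffeomorphism of $\R^n$
onto $B(0,1+\theta)$ that is the identity on $\overline\B$.
\end{proof}

Next we shrink the balls of radius $1/4$ to radius $\delta\leq1/10$. It
is important that this distorts the final surface only by a factor
comparable to
\[
L=\log(1/\delta).
\]
From now on, $C$ denotes constants that depend only on $n$ and $\theta$.
Let
\[
\varphi_0(r)=\max\Big\{r,\ \tfrac13\min\big(r/\delta,\,
(r/\delta)^{1/(10L)}\big)\Big\}.
\]
Define $\log\varphi$ by convolving $\log\varphi_0$, as a function of
$\log r$, with a fixed even mollifier supported in $[-1/10,1/10]$. Then
$\varphi(r)=r/(3\delta)$ for $r\leq\delta/2$, $\varphi(r)=r$ for
$r\geq0.45$, $\varphi(\delta)>1/4$, and
$1/(10L)\leq r\varphi'/\varphi\leq1$. Put
$\psi(x)=\varphi(|x|)x/|x|$ on $[-1/2,1/2]^d$, and extend $\psi$ so that
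$\psi(x)-x$ is periodic. The matrix $D\psi$ is symmetric and positive,
and
\[
1\leq\|D\psi\|\leq\frac1\delta,\qquad
\|D\psi\|\|(D\psi)^{-1}\|\leq10L,\qquad
\|D^2\psi\|\leq\frac C\delta\|D\psi\|.
\]
With $W$ parametrized by $0\leq t\leq1$, set
\[
W_\delta(x,t)=W\big((1-t)x+t\psi(x),\,t\big),\qquad Y_\delta=Y\circ\psi.
\]
Then $W_\delta$ is a periodic sweep from $Z$ to $Y_\delta$, and
\begin{equation}\label{eq:Wdelta}
|W_\delta|\leq1+\theta,\qquad \|(DW_\delta)^{-1}\|\leq CL,\qquad
|Y_\delta(x)|\leq\theta\ \mbox{ if }\dist(x,\Z^d)\geq\delta.
\end{equation}
Let $V$ be the matrix with positive determinant whose first $d$ columns
are those of $DY_\delta$, and whose last column is orthogonal to them
and has length $\|D\psi\|$. For a suitable $\kappa=CL\geq2$, which we
now fix,
\begin{equation}\label{eq:V}
\|V\|\|V^{-1}\|\leq\kappa,\qquad \frac1C\leq\|V\|\leq\frac C\delta,
\qquad \|DV\|\leq\frac C\delta\|V\|.
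\end{equation}

\section{Adding one layer}\label{sec:layer}
Keep $\theta$, $\delta$ and $\kappa$ as above, and let
$J:\R^d\to\R^n$ be the inclusion. A {\sf frame} for a Lipschitz map
$\phi:\R^d\to\R^n$ is a Lipschitz field $A$ of $n\times n$ matrices,
with $A$ and $A^{-1}$ bounded, such that
\[
\det A>0,\qquad \|A\|\|A^{-1}\|\leq\kappa,\qquad
\|A^{-1}D\phi-J\|\leq\frac1{4C_0}\quad\mbox{a.e.}
\]
In particular $\|D\phi\|\leq2\|A\|$. For example, $V$ is a frame for
$Y_\delta$. All inequalities between functions below are pointwise.

\begin{proposition}\label{prop:layer}
There is $C_1=C_1(n,\theta)$ such that the following holds with
$\tau=\kappa^{-C_1}$. Let $\phi$ have a frame $A$. Let $q:\R^d\to\R^n$
and $\lambda:\R^d\to(0,\infty)$ be Lipschitz, with $\lambda$ bounded.
Let $N\geq1$ and $a\in\R^d$, and suppose that
\begin{equation}\label{eq:hyp}
\begin{gathered}
|q-\phi|\leq(1-\theta)\lambda,\\
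\|A\|+\|Dq\|+|\nabla\lambda|\leq\tau N\lambda,\qquad
\|DA\|\leq\tau N\|A\|.
\end{gathered}
\end{equation}
Put $\omega=\log(N\lambda/\|A\|)$ and $T=\sup\omega$. Then there is a
sweep $F$ from $\phi$ to a map $\phi'$, defined on a slab of thickness
at most $4T/N$, such that:
\begin{enumerate}
\item $|F(x,t)-q(x)|\leq(1+\theta)\lambda(x)$;
\item $|\phi'(x)-q(x)|\leq\theta\lambda(x)$ if
$\dist(Nx+a,\Z^d)\geq\delta$;
\item $\phi'$ has a frame $A'$ with
$N\lambda/C\leq\|A'\|\leq CN\lambda/\delta$ and
$\|DA'\|\leq(CN/\delta)\|A'\|$;
\item $F$ is $K$-quasiregular and $\|DF\|\geq\|A\|/K$ a.e., where $K$
depends only on $n$, $\theta$, $\delta$ and an upper bound for
$\sup\omega/\inf\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Changing variables to $(Nx+a,Nt)$ and replacing $A$ by $A/N$, we may
assume that $N=1$ and $a=0$. We will need finitely many conditions of
the form $C\kappa^C\tau^{1/2}\leq1$. Since $\kappa\geq2$, they all hold
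when $C_1$ is large.

Write $A=UP$, with $U$ a rotation and $P$ symmetric and positive. If a
dot denotes a directional derivative, then $X=U^T\dot U$ satisfies
$XP+PX=U^T\dot A-\dot A^TU$. Hence
\[
\|DU\|\leq C\|A^{-1}\|\|DA\|\leq C\kappa\tau.
\]
Put $r=2\tau^{-1/2}\|A\|$. Then $r\leq2\tau^{1/2}\lambda$ and
$|\nabla r|\leq\tau r$. The sweep has four parts. In each of them $t$ is
counted from $0$.

\emph{Curling.} Let
\[
F=\phi+A(G-x),\qquad 0\leq t\leq t_1,\qquad\mbox{where }
\Lambda e^{t_1-1}=\tau^{-1/2}.
\]
By the definition of a frame,
\[
\|A^{-1}DF-DG\|\leq\frac1{4C_0}+C\kappa\tau e^t.
\]
Since $\|(DG)^{-1}\|\leq C_0e^{-t}$, (\ref{eq:pert}) applies and gives
(4) for this part. It starts at $\phi$ and ends at $\phi+\tau^{-1/2}AZ$.

\emph{Rounding.} Let
\[
F=\phi+BZ,\qquad B=(1-t)\tau^{-1/2}A+trU,\qquad 0\leq t\leq1.
\]
We have $\|B\|\leq r$, $\|B^{-1}\|\leq2\kappa/r$ and
$\|D_xB\|\leq C\kappa\tau r$. The matrix
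\[
S=B^{-1}\partial_tB=\big((1-t)\tau^{-1/2}P+trI\big)^{-1}
\big(rI-\tau^{-1/2}P\big)
\]
is symmetric, with eigenvalues in $[1/2,2\kappa]$, and
\[
\|B^{-1}DF-(DZ,SZ)\|\leq C\kappa\tau^{1/2}+C\kappa^2\tau.
\]
The columns of $DZ$ span $Z^\perp$, so
$\det(DZ,SZ)=\langle SZ,Z\rangle\det(DZ,Z)\geq1/C$. By Cramer's rule,
$\|(DZ,SZ)^{-1}\|\leq C\kappa$. Again (\ref{eq:pert}) gives (4). This
part ends at $\phi+rUZ$. Throughout the first two parts,
$|F-\phi|\leq Cr\leq\theta\lambda$, so (1) holds there.

\emph{Inflating.} For $0\leq t\leq T$ let
\[
F=\phi+\sigma(q-\phi)+\rho\,UZ,\qquad
\rho=r^{1-t/T}\lambda^{t/T},\qquad \sigma=\frac{\rho-r}{\lambda-r}.
\]
Then $|\nabla_x\rho|\leq\tau\rho$, $0\leq\sigma\leq\rho/\lambda$,
$|\nabla_x\sigma|\leq C\tau\rho/\lambda$, and
$\|D\phi\|\leq\tau^{1/2}\rho$. Therefore
\[
\|(\rho U)^{-1}D_xF-DZ\|\leq C\tau^{1/2}+C\kappa\tau,
\]
while
\[
(\rho U)^{-1}\partial_tF=\frac{\log(\lambda/r)}T\,(Z+v),\qquad
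|v|=\frac{|q-\phi|}{\lambda-r}\leq1-\frac\theta2.
\]
The matrix $(DZ,Z+v)$ is bounded and has determinant at least
$(\theta/2)\det(DZ,Z)$. So (\ref{eq:pert}) applies after the last column
is divided by $\log(\lambda/r)/T$. Since $\omega\geq\log(1/\tau)$, we
have $\omega/3\leq\log(\lambda/r)\leq\omega$. Thus this scalar factor
lies between $\inf\omega/(3\sup\omega)$ and $1$, and (4) follows. Also
$\rho=(1-\sigma)r+\sigma\lambda$, so that
\[
|F-q|\leq(1-\sigma)(|q-\phi|+r)+\sigma\lambda\leq\lambda.
\]
This part ends at $q+\lambda UZ$.

\emph{Returning.} Let
\[
F=q+\lambda UW_\delta,\qquad 0\leq t\leq1.
\]
Here $\|(\lambda U)^{-1}DF-DW_\delta\|\leq C\kappa\tau$. So
(\ref{eq:Wdelta}) and (\ref{eq:pert}) give (1), (2) and (4), with
$\phi'=q+\lambda UY_\delta$.

Set $A'=\lambda UV$. Because $\lambda U$ is conformal,
$\|A'\|\|(A')^{-1}\|\leq\kappa$. Moreover,
$\|D\phi'-A'J\|\leq C\kappa\tau\lambda$ and
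$\|(A')^{-1}\|\leq C\kappa/\lambda$. So $A'$ is a frame for $\phi'$, and
(3) follows from (\ref{eq:V}). The total thickness is $t_1+T+2\leq4T$.
\end{proof}

\section{A proof of Theorem \ref{thm:main}}\label{sec:pfone}
Let $H=\{(x,t):t<0\}$. A sense-preserving M\"obius map of $\B$ onto $H$
preserves nontangential approach, and we can choose it so that the point
sent to $\infty$ is not an atom of $\mu$. So we may assume that $\mu$
and $g$ are given on $\R^d$, and construct a map $F:H\to\Omega$. Take
$\theta=\delta=1/50$.

Let $\varrho(y)=\min(1,\dist(y,\partial\Omega))$, and let $d_\Omega$ be
the length metric on $\Omega$ with density $1/\varrho$. Then
$|y-y'|\leq d_\Omega(y,y')$, and
\begin{equation}\label{eq:metric}
d_\Omega(y',y'')\leq\frac{2|y'-y''|}{\varrho(y)}\qquad
\mbox{for $y',y''\in B(y,\varrho(y)/2)$}.
\end{equation}

Pick $y_0\in\Omega$ and a small $c>0$. We begin with the map
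$y_0+ce^tZ(x)$ on the half-space $t\leq0$, followed by the sweep
$y_0+cW_\delta$. It ends at $\phi_0=y_0+cY_\delta$, which has the frame
$cV$. We will add layers ending at $\phi_1,\phi_2,\dots$, and we write
\[
m_k(x)=d_\Omega(\phi_k(x),g(x)).
\]
Replacing $d\mu$ by $d\mu/(1+m_0)$, we may assume that
$\int m_0\,d\mu<\infty$.

Suppose that $\phi_k$ has a frame and has relatively compact image in
$\Omega$. Put $\varrho_k=\varrho\circ\phi_k$ and
$\hat s_k=\min(1,m_k)/100$. We claim that there is a Borel map $\hat w_k$
with $|\hat w_k|\leq1/2$ and
\begin{equation}\label{eq:descent}
d_\Omega(\phi_k+\varrho_k\hat s_k\hat w_k,\,g)\leq m_k-\hat s_k/3.
\end{equation}
This is trivial where $m_k=0$. Elsewhere, (\ref{eq:metric}) shows that
$g$ lies outside the ball $B(\phi_k,\varrho_k\hat s_k/2)$. A path from
$\phi_k$ needs $d_\Omega$-length at least
$\hat s_k/(2+\hat s_k)>\hat s_k/3$ to leave that ball. So the exit point
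of a nearly shortest path to $g$ gives strict inequality in
(\ref{eq:descent}). We can therefore let $\hat w_k(x)$ be the first
suitable term of a fixed dense sequence in $\overline B(0,1/2)$.

Choose Lipschitz functions $s_k$ and $w_k$ with
$0<\inf s_k\leq s_k\leq1/100$, $|w_k|\leq1/2$, and
\begin{equation}\label{eq:approx}
\int\big(|s_k-\hat s_k|+|s_kw_k-\hat s_k\hat w_k|\big)\,d\mu\leq2^{-k}.
\end{equation}
Set $\lambda_k=\varrho_ks_k$ and $q_k=\phi_k+\lambda_kw_k$. Let
$\ell_k\geq1$ bound the Lipschitz constants of $\phi_j$ and $\lambda_j$
for all $j\leq k$.

For all large $N$, (\ref{eq:hyp}) holds, and $\omega-\log N$ is a
bounded function independent of $N$. So we can fix $N=N_k$ so large that
also $\sup\omega\leq2\inf\omega$ and $4T/N_k\leq2^{-k}/\ell_k$. Let
$\chi_k$ be the indicator function of
$\{x:\dist(N_kx+a,\Z^d)<\delta\}$. By averaging over $a\in[0,1]^d$, we
find an $a$ with
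\begin{equation}\label{eq:shift}
\int s_k\chi_k\,d\mu\leq(2\delta)^d\int s_k\,d\mu.
\end{equation}
Proposition \ref{prop:layer} now gives the $k$-th layer, with dilatation
bounded in terms of $n$ alone. In this layer
\begin{equation}\label{eq:move}
|F(x,t)-\phi_k(x)|\leq2\lambda_k(x)\leq\varrho_k(x)/50.
\end{equation}
So the layer is mapped into $\Omega$, and $\phi_{k+1}$ again has a frame
and a relatively compact image. This completes the induction.

By (\ref{eq:metric}), (\ref{eq:descent}), and parts (1) and (2) of the
proposition,
\[
m_{k+1}\leq m_k-\frac{\hat s_k}3+2|s_kw_k-\hat s_k\hat w_k|
+2(\theta+\chi_k)s_k.
\]
We have $2\theta+2(2\delta)^d<1/12$. Integrating and using
(\ref{eq:approx}) and (\ref{eq:shift}), we get
\[
\int m_{k+1}\,d\mu\leq\int m_k\,d\mu-\frac14\int\hat s_k\,d\mu+2^{1-k}.
\]
Hence $\sum_k\int(\hat s_k+s_k)\,d\mu<\infty$. It follows that, for
$\mu$-almost every $x$,
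\begin{equation}\label{eq:conv}
\phi_k(x)\to g(x)\qquad\mbox{and}\qquad\lambda_k(x)\to0.
\end{equation}

The layers have finite total thickness. After a translation in $t$, they
define, together with the initial pieces, a non-constant, locally
Lipschitz, $K(n)$-quasiregular map $F:H\to\Omega$. Let $x$ satisfy
(\ref{eq:conv}), and let $(x',t)$ be a point of the $k$-th layer in the
cone $|x'-x|\leq M|t|$. Then $|t|\leq2^{1-k}/\ell_k$, so by
(\ref{eq:move}),
\[
|F(x',t)-\phi_k(x)|\leq2\lambda_k(x)+3\ell_k|x'-x|
\leq2\lambda_k(x)+6M2^{-k}.
\]
Thus $F$ has the nontangential limit $g(x)$ at $x$. This proves Theorem
\ref{thm:main}.

\section{A proof of Theorems \ref{thm:small} and \ref{thm:fatou}}
\label{sec:pftwo}
To control dimension we must use frequencies that grow geometrically,
with a ratio not much larger than $1/\delta$. We may assume that
$\epsilon<1$. Put $\gamma=\epsilon/(2d)$, and fix $\theta$ with
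$(4\theta)^\gamma\leq1/4$. Let
\[
N=\lceil C_2/(\delta\tau)\rceil,
\]
where $C_2=C_2(n,\theta)\geq1$ is specified below. Then $N\geq1/\delta$,
while $\delta N\leq CL^C$. So we can fix $\delta$ so small that
\begin{equation}\label{eq:N}
2(4\delta N)^d\leq N^{\epsilon/2}\qquad\mbox{and}\qquad
N\theta^2\geq2.
\end{equation}

We construct a map $F:H\to H$ that sends most vertical lines to
infinity. Begin with a translation of a lower half-space that ends at
$\phi_0(x)=(x,-2/\tau)$, with frame $A_0=I$. Given $\phi_k$, let
$u_k=-\langle\phi_k,e_n\rangle$ be its depth in $H$, and set
\[
\lambda_k=\frac{u_k}{4\theta},\qquad
q_k=\phi_k-(1-\theta)\lambda_ke_n.
\]
The $k$-th layer is given by Proposition \ref{prop:layer}, with
frequency $N^k$ and $a=0$. By (1), in this layer
\begin{equation}\label{eq:depth}
|F-\phi_k|\leq2\lambda_k,\qquad
\frac{u_k}2\leq-\langle F,e_n\rangle\leq\frac{u_k}\theta.
\end{equation}
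By (2),
\begin{equation}\label{eq:gain}
u_{k+1}(x)\geq\frac{u_k(x)}{4\theta}\qquad
\mbox{if $\dist(N^kx,\Z^d)\geq\delta$}.
\end{equation}

We must check (\ref{eq:hyp}). It is clear for $k=0$. If it holds for
$k$, then $\lambda_k/2\leq\lambda_{k+1}\leq\lambda_k/\theta$ by
(\ref{eq:depth}), and (3) gives
\[
\frac{N^k\lambda_{k+1}}C\leq\|A_{k+1}\|\leq
\frac{CN^k\lambda_{k+1}}\delta,\qquad
\|DA_{k+1}\|\leq\frac{CN^k}\delta\|A_{k+1}\|.
\]
Also $\|Dq_{k+1}\|+|\nabla\lambda_{k+1}|\leq C\|A_{k+1}\|$. So
(\ref{eq:hyp}) holds for $k+1$ if $C_2$ is large. The same estimates
show that $\log(1/\tau)\leq\omega\leq\log(CN)$ in every layer. Hence the
dilatations are uniformly bounded and the thicknesses are summable.
After a translation in $t$ we obtain a quasiregular map $F:H\to H$.

Let $E_k$ be the set of $x$ such that $\dist(N^jx,\Z^d)<\delta$ for more
than $(1-\gamma)k$ of the indices $0\leq j<k$. By (\ref{eq:depth}) and
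(\ref{eq:gain}),
\begin{equation}\label{eq:escape}
u_k(x)\geq2^{-k}(4\theta)^{-\gamma k}u_0\geq2^ku_0\qquad
\mbox{for $x\notin E_k$}.
\end{equation}
An $N$-adic cube of side $N^{-j}$ has $N^d$ children, and at most
$(4\delta N)^d$ of them meet the set where $\dist(N^jx,\Z^d)<\delta$.
There are at most $2^k$ choices for the set of indices. So, within a
unit cube, the number of $N$-adic cubes of side $N^{-k}$ needed to cover
$E_k$ is at most
\begin{equation}\label{eq:count}
2^kN^{d\gamma k}(4\delta N)^{dk}\leq N^{\epsilon k},
\end{equation}
by (\ref{eq:N}). It follows that
\[
E^+=\bigcap_m\bigcup_{k\geq m}E_k
\]
has Hausdorff dimension at most $\epsilon$. Each set
$\bigcap_{k\geq m}E_k$ has, locally, upper box dimension at most
$\epsilon$. So
\[
E^-=\bigcup_m\bigcap_{k\geq m}E_k
\]
has packing dimension at most $\epsilon$. By (\ref{eq:depth}) and
(\ref{eq:escape}), as $t\to0$ the function $|F(x,t)|$ tends to $\infty$
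if $x\notin E^+$, and is unbounded if $x\notin E^-$.

Let $\Psi:\B\to H$ be a sense-preserving M\"obius map, and let
$e=\Psi^{-1}(\infty)$. If a bounded quasiregular map of $H$ has a limit
along a vertical line, or along the image of a radius, then it has that
nontangential limit \cite{MR}. Indeed, its blow-ups at the boundary
point form a normal family. Each limit of blow-ups is constant on a ray,
and hence constant, since non-constant quasiregular maps are discrete;
see \cite{R} for these facts.

\begin{proof}[Proof of Theorem \ref{thm:small}:]
Let $f=\Psi^{-1}\circ F\circ\Psi$. By the above, $f^*=e$ outside
$E=\Psi^{-1}(E^+)\cup\{e\}$. It remains to bound $\|Df\|$ from below.
Let $c$ denote positive constants independent of $k$. At the point
$\Psi^{-1}(z)$,
\[
\|Df\|\geq c\,\|DF(z)\|\,\frac{1+|z|^2}{1+|F(z)|^2}
\geq\frac{c\,\|DF(z)\|}{1+|F(z)-z|^2}.
\]
On the initial half-space $F$ is a translation, so the right side is
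constant. In the $k$-th layer, (\ref{eq:depth}) gives
$|F(z)-z|\leq\theta^{-k}/c$. Part (4) of Proposition \ref{prop:layer}
gives $\|DF\|\geq cN^k\lambda_k\geq c(N/2)^k$. So
$\|Df\|\geq c(N\theta^2/2)^k\geq c$, by (\ref{eq:N}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fatou}:]
We may assume that $\epsilon<d-\dim X$. For $z\in H$, let $p=p(z)$ be
the stereographic image of $z/|z|$ in the unit ball of $\R^d$. The map
$z\mapsto(\log|z|,p)$ has bounded distortion and sends $H$ onto a round
cylinder. We wind that cylinder around a solid torus:
\[
h(z)=\big((2+p_1)\cos\log|z|,\ (2+p_1)\sin\log|z|,\ p_2,\dots,p_d\big).
\]
After a reflection if necessary, $h$ is a bounded quasiregular map. It
has no limit along any path on which $|z|$ is unbounded. So $h\circ F$
has no vertical limit at any $x\notin E^-$, and no limit as
$t\to-\infty$.

Let $X'=\Psi(X\setminus\{e\})$. The Hausdorff dimension of a product is
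at most the Hausdorff dimension of one factor plus the packing dimension
of the other \cite[Theorem 8.10]{Ma}. Hence the difference set $X'-E^-$
has dimension less than $d$, and there is $b\in\R^d$ with
$(E^-+b)\cap X'=\emptyset$. The bounded quasiregular map
\[
\zeta\mapsto h\big(F(\Psi(\zeta)-b)\big)
\]
can have radial limits only on $\Psi^{-1}(E^-+b)$. This set has packing
dimension at most $\epsilon$ and is disjoint from $X$.
\end{proof}

\begin{thebibliography}{KMV}

\bibitem[A]{A} A.~B. Aleksandrov, \emph{The existence of inner functions
in a ball}, Mat. Sb. \textbf{118} (1982), 147--163.

\bibitem[Al]{Al} J.~W. Alexander, \emph{Note on Riemann spaces}, Bull.
Amer. Math. Soc. \textbf{26} (1920), 370--372.

\bibitem[BA]{BA} A.~Beurling and L.~Ahlfors, \emph{The boundary
correspondence under quasiconformal mappings}, Acta Math. \textbf{96}
(1956), 125--142.

\bibitem[CM]{CM} S.-Y.~A. Chang and D.~E. Marshall, \emph{On a sharp
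inequality concerning the Dirichlet integral}, Amer. J. Math.
\textbf{107} (1985), 1015--1033.

\bibitem[DP]{DP} D.~Drasin and P.~Pankka, \emph{Sharpness of Rickman's
Picard theorem in all dimensions}, Acta Math. \textbf{214} (2015),
209--306.

\bibitem[E]{E} M.~Ess\'en, \emph{Sharp estimates of uniform harmonic
majorants in the plane}, Ark. Mat. \textbf{25} (1987), 15--28.

\bibitem[FI]{FI} R.~L. Frank and P.~Ivanisvili, \emph{The sharp constant
in the Chang--Marshall inequality}, arXiv:2610.15378.

\bibitem[HR]{HR} J.~Heinonen and S.~Rickman, \emph{Geometric branched
covers between generalized manifolds}, Duke Math. J. \textbf{113}
(2002), 465--529.

\bibitem[KMV]{KMV} P.~Koskela, J.~J. Manfredi and E.~Villamor,
\emph{Regularity theory and traces of $\mathcal A$-harmonic functions},
Trans. Amer. Math. Soc. \textbf{348} (1996), 755--766.

\bibitem[M]{M} D.~E. Marshall, \emph{A new proof of a sharp inequality
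concerning the Dirichlet integral}, Ark. Mat. \textbf{27} (1989),
131--137.

\bibitem[MR]{MR} O.~Martio and S.~Rickman, \emph{Boundary behavior of
quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I \textbf{507}
(1972).

\bibitem[MS]{MS} O.~Martio and U.~Srebro, \emph{Locally injective
automorphic mappings in $\R^n$}, Math. Scand. \textbf{85} (1999),
49--70.

\bibitem[Ma]{Ma} P.~Mattila, \emph{Geometry of sets and measures in
Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[N]{N} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math.
\textbf{60} (1954), 383--396.

\bibitem[PW]{PW} P.~Pankka and J.-M. Wu, \emph{Quasiregular cobordism
theorem}, arXiv:1904.09095.

\bibitem[PC]{PC} P.~Poggi-Corradini, \emph{Mapping properties of
analytic functions on the disk}, Proc. Amer. Math. Soc. \textbf{135}
(2007), 2893--2898.

\bibitem[PCR]{PCR} P.~Poggi-Corradini and K.~Rajala, \emph{An egg-yolk
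principle and exponential integrability for quasiregular mappings}, J.
London Math. Soc. \textbf{76} (2007), 531--544.

\bibitem[Ra]{Ra} K.~Rajala, \emph{Radial limits of quasiregular local
homeomorphisms}, Amer. J. Math. \textbf{130} (2008), 269--289.

\bibitem[R1]{R85} S.~Rickman, \emph{The analogue of Picard's theorem for
quasiregular mappings in dimension three}, Acta Math. \textbf{154}
(1985), 195--242.

\bibitem[R2]{R} S.~Rickman, \emph{Quasiregular mappings},
Springer-Verlag, 1993.

\bibitem[T]{T} P.~Tukia, \emph{Hausdorff dimension and quasisymmetric
mappings}, Math. Scand. \textbf{65} (1989), 152--160.

\bibitem[W]{W} T.~H. Wolff, \emph{Gap series constructions for the
$p$-Laplacian}, J. Anal. Math. \textbf{102} (2007), 371--394.

\bibitem[Z]{Zo} V.~A. Zorich, \emph{A theorem of M.~A. Lavrent'ev on
quasiconformal space maps}, Mat. Sb. \textbf{74} (1967), 417--433.

\end{thebibliography}

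\end{document}
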